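\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}

\title{Analytic isometric immersions of closed surfaces into $\R^4$\\ and perturbation of non-free immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every closed real analytic Riemannian surface, and hence also the hyperbolic plane, has a real analytic isometric immersion into $\R^4$. These immersions are small perturbations of smooth ones. To obtain them we prove that, for $q>n(n+1)/2$, a smooth isometric immersion of a closed analytic $n$-manifold into $\R^q$ is a $C^\infty$ limit of analytic isometric immersions, provided it has a non-characteristic covector at each point.
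\end{abstract}

\section{Introduction}

Two dimensions govern the analytic isometric immersion problem for a Riemannian $n$-manifold. The first is $s=n(n+1)/2$, where the problem is locally solvable by the theorem of Janet and Cartan \cite{Jan,Car1}. The second is $s+n$, the least dimension in which a map can be \emph{free}, that is, can have linearly independent first and second derivatives. At a free map the linearized problem is solved by linear algebra. The global analytic theorems of Nash \cite{Nas2}, Greene and Jacobowitz \cite{GrJa} and Gromov \cite{Gro1} rest on this fact, which is not available in $\R^q$ for $s<q<s+n$. The first case of this intermediate range is that of surfaces in $\R^4$.

This case is also critical for a geometric reason. A closed surface in $\R^3$ has a point of positive curvature, so $\R^4$ is the smallest space that might contain all closed surfaces isometrically. For a long time only special metrics could be treated there, notably flat tori, through the constructions of Bianchi \cite{Bia} and Kitagawa \cite{Kit} and the perturbations of Hopf tori found by G\'alvez and Mira \cite{GaMi}. For general closed surfaces Gromov \cite[\S 3.2.4]{Gro1} reached $\R^5$, and he raised the four-dimensional question again in \cite{Gro2}. Its $C^\infty$ version was settled recently in the preprint \cite{OAI}. The immersions obtained there are limits of infinitely many localized oscillations, and nothing makes them analytic when the metric is.

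Here we settle the analytic version. We prove in Theorem \ref{surf} that \emph{every closed real analytic Riemannian surface has a real analytic isometric immersion into $\R^4$}. In particular the hyperbolic plane and the round projective plane have such immersions. The dimension is optimal.

This is deduced from a result that holds in all dimensions, and for every $q>s$. Call an immersion \emph{admissible} if at each point its second fundamental form is injective on the symmetric square of some tangent hyperplane. This is the non-degeneracy condition of the Janet--Cartan theorem, and for a surface it only says that the second fundamental form is nowhere zero. Theorem \ref{approx} states that \emph{every smooth admissible isometric immersion of a closed analytic manifold into $\R^q$, $q>s$, is a $C^\infty$ limit of analytic isometric immersions}. So freeness is not needed to pass from smooth to analytic solutions: one dimension above the local bound is enough. The analytic immersions that we find can moreover be bent in infinitely many independent ways.

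The paper is arranged in three steps. In Section 2 we fix the metric and study the jets of its isometric immersions. We show that the linearized equation can be solved by a differential operator, except on a set of jets of codimension greater than $n$. The given immersion may lie entirely in this exceptional set, and ordinary transversality cannot move it away, because it would change the metric.

In Section 3 we get around this. We shrink the immersion slightly, insert free parameters, and restore the metric by small waves up to an error $\ep^N$. For most parameters the new map stays away from the exceptional set by a power of $\ep$ that does not depend on $N$. In Section 4 we remove the error by Newton's method in a complex neighbourhood of the manifold, and prove the main theorems.

Several of our tools come from earlier work. Gromov \cite[\S 2.3.8]{Gro1} inverted generic underdetermined operators by passing to the adjoint and then crossing non-characteristic hypersurfaces, and De Leo \cite{DeL} applied this to certain non-free maps. We use both ideas, although we must work with a prescribed metric and not with a generic map. The decomposition of the metric in Section 3 is Nash's \cite{Nas1}, and the absorption of errors into amplitudes is K\"all\'en's \cite{Kal}. The use of good phases with rapidly increasing weights, and the solution of the linearized equation mode by mode, appear for surfaces in \cite{OAI}. Newton's method with an approximate right inverse is due to Zehnder \cite{Zeh}. No result of \cite{OAI} is used in Theorem \ref{approx}; that preprint supplies the smooth immersion in Theorem \ref{surf}.

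\section{Study of the isometric jets}

From now on $(M,g)$ is a closed real analytic Riemannian manifold of dimension $n\ge2$, and $q>s=n(n+1)/2$. Products of $1$-forms are symmetric products, and the scalar product is extended to complex vectors bilinearly. For $F,w:M\to\R^q$ we put
$$E(F)=dF\cdot dF-g,\qquad L_Fw=2\,dF\cdot dw,$$
so that $E(F+w)=E(F)+L_Fw+dw\cdot dw$. Let $f$ be isometric, with normal bundle $\cN$ and second fundamental form $\sigma$. For a $1$-form $\alpha$ and a normal field $\nu$,
\begin{equation}\label{lin}
L_f\big(df(\alpha^\sharp)+\nu\big)=2\nabla^{\rm s}\alpha-2\,\sigma\cdot\nu ,
\end{equation}
where $\nabla^{\rm s}$ is the symmetrized covariant derivative.

\begin{defi}
A real or complex covector $\xi$ is \emph{good} if $\sigma$ is injective on $S^2(\ker\xi)$, and \emph{bad} otherwise. An immersion, or a jet of an immersion, is \emph{admissible} if it has a good covector at each point.
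\end{defi}

By duality, $\xi$ is good if and only if the map
\begin{equation}\label{symb}
T^*_xM\oplus\cN_x\to S^2T_x^*M,\qquad(\alpha,\nu)\mapsto\xi\alpha-\sigma\cdot\nu
\end{equation}
is onto. The letter $\Delta$ will denote any maximal minor of this map. The minors are homogeneous polynomials in $\xi$, and their common zeros are the bad covectors. So good covectors are dense in the admissible case. For a good $\xi\neq0$, let $\Pi_\xi\subset\cN_x$ be the orthogonal of $\sigma(S^2\ker\xi)$. It has dimension $q-s>0$, and it consists of the $\nu$ for which $\sigma\cdot\nu$ is divisible by $\xi$.

Let $\sigma$ be admissible. On $T_xM$, take $1$-forms $\alpha$ and $\cN_x$-valued functions $\varphi$ that are homogeneous polynomials of degrees $j+1$ and $j$ respectively. The map
\begin{equation}\label{poly}
(\alpha,\varphi)\mapsto\partial^{\rm s}\alpha-\sigma\cdot\varphi
\end{equation}
is onto the symmetric tensors of degree $j$. Indeed, a functional that kills its image is a polynomial $T(\xi)$ with values in $S^2T_xM$ such that $T(\xi)\xi=0$ and $\sigma(T(\xi))=0$, and this vanishes at all good $\xi$. For $j\ge2$, let $\fg_j$ be the space of those $\varphi$ for which $\sigma\cdot\varphi$ is in the image of $\partial^{\rm s}$. It contains the \emph{plane waves} $\nu\,(\xi\cdot x)^j$, $\nu\in\Pi_\xi$. Since $\partial^{\rm s}$ is injective in degrees $\geq2$,
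\begin{equation}\label{dim}
\dim\fg_j\ge(q-s)\binom{j+n-1}{n-1}.
\end{equation}

Let $J^k$ be the bundle of $k$-jets of maps $M\to\R^q$, modulo translations. For $k\ge2$, let $\Gamma_k\subset J^k$ be the set of admissible jets that have a representative $F$ with $j^k_xE(F)=0$. The next lemma is the formal part of the Janet--Cartan theorem (compare \cite[Ch.\ III]{BCG}).

\begin{lem}\label{janet}
Let $k\ge2$.
\begin{enumerate}
\item On each fibre of $J^{k+1}$, the map $j^{k+1}F\mapsto j^kE(F)$ is a submersion at its admissible zeros.
\item $\Gamma_2$ is an analytic manifold and $\Gamma_2\to M$ is a submersion. The tangent spaces to its fibres are spanned by $\fg_2$ and the infinitesimal rotations of $\R^q$.
\item $\Gamma_{k+1}\to\Gamma_k$ is an affine bundle modelled on $\fg_{k+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Use normal coordinates, and add to $F$ the polynomial $w=dF_0(\alpha^\sharp)+\varphi$, with $(\alpha,\varphi)$ as in \eqref{poly}. From $(L_Fw)_{il}=\partial_i(w\cdot F_l)+\partial_l(w\cdot F_i)-2F_{il}\cdot w$ we get
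$$L_Fw=2\partial^{\rm s}(\alpha+\alpha_\varphi)-2\sigma\cdot\varphi+O(|x|^{j+1}),$$
where $\alpha_\varphi$ is linear in $\varphi$. So the linearization of $j^kE$ is triangular with surjective diagonal blocks, which gives 1.

The equation $j^kE=0$ determines the tangential part of the terms of degree $k+1$ of $F$, and leaves their normal part free. For $j\ge3$ we have $dw\cdot dw=O(|x|^{j+1})$, so the terms of degree $j$ of $E$ are affine in $(\alpha,\varphi)$. This gives 3.

Finally, a point of $\Gamma_2$ is an isometric $1$-jet together with an admissible $\sigma$ satisfying the Gauss equation. That equation says that the quadratic terms of $E$ lie in the image of $\partial^{\rm s}$. By \eqref{poly} with $j=2$, its differential in $\sigma$ is onto and has kernel $\fg_2$.
\end{proof}

Fix $z\in\Gamma_2$ and analytic coordinates around its base point. Let $\cR_2$ be the ring of germs at $z$ of holomorphic functions on the complexification of $\Gamma_2$. Let $\cR_k$ be the ring of functions on $\Gamma_k$ generated by $\cR_2$ and the derivatives of $f$ of order at most $k$. By Lemma \ref{janet}, $\cR_{k}$ is a polynomial ring over $\cR_{k-1}$ in $\dim\fg_k$ variables. The union $\cR$ of these Noetherian domains carries the total derivatives $D_i:\cR_k\to\cR_{k+1}$. We write $D\psi=\sum D_i\psi\,dx_i$, and we regard $L=L_f$ as a differential operator with coefficients in $\cR$. Define
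$$\cJ=\{\psi\in\cR:\ L\circ P=\psi\,\Id\ \text{ for some differential operator $P$ over }\cR\}.$$
This is an ideal, because $P$ may be composed on the right with multiplication by any element. Denominators can be cleared in the same way: if $L$ has a right inverse over $\cR[1/u]$, then a power of $u$ lies in $\cJ$.

\begin{pro}\label{height}
For $k$ large, the ideal $\cJ\cap\cR_k$ is either $\cR_k$ or has height greater than $n$.
\end{pro}

The proof needs four lemmas.

\begin{lem}\label{cross}
If $\psi\in\sqrt\cJ$, then $\Delta(D\psi)\in\sqrt\cJ$ for every minor $\Delta$.
\end{lem}
\begin{proof}
Assume $\Delta(D\psi)\ne0$ and work over $\cR[1/\Delta(D\psi)]$. Cramer's rule gives linear maps $h\mapsto\alpha(h),\nu(h)$ with $2(D\psi)\alpha(h)-2\sigma\cdot\nu(h)=h$. For $a\ge0$ put
$$P_ah=\psi^a\nu(h)+\frac{\psi^{a+1}}{a+1}\,df(\alpha(h)^\sharp).$$
By \eqref{lin}, $LP_a=\psi^a\Id+\psi^{a+1}Q_a$ for some operator $Q_a$. Using this for $a=0,1,\dots,m-1$ we can write $\Id=LP+\psi^mQ$. If $LP'=\psi^m\Id$, then $P+P'Q$ is a right inverse of $L$.
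\end{proof}

\begin{lem}\label{nonzero}
$\cJ\ne0$.
\end{lem}
\begin{proof}
Suppose $\cJ=0$, and let $\mathcal K$ be the field of fractions of $\cR$. Then the adjoint $L^*T=-2\partial_i(T^{ij}f_j)$ has no left inverse over $\mathcal K$. This means that the linear equations $D^\beta(L^*T)=0$, in which the derivatives of $T$ are independent unknowns, do not imply $T=0$. So they have a solution in $\mathcal K$ whose part of order zero is not zero. We view this solution, and also $f$ and $g$, as formal Taylor series over $\mathcal K$. After a real linear change of coordinates, $dx_1$ is good at $z$ and $T^{11}(0)\neq0$.

Let the indices $a,b,c,d$ run from $2$ to $n$. The series satisfy
$$T^{ij}\sigma_{ij}=0,\qquad\partial_iT^{il}+\Gamma^l_{ij}T^{ij}=0,\qquad\sigma_{ij}=f_{ij}-\Gamma_{ij}^lf_l,$$
and the Gauss equation gives $\sigma_{11}\cdot\sigma_{cd}$ in terms of $\sigma_{1c}\cdot\sigma_{1d}$ and the metric. Multiply the first equation by $\sigma_{cd}$. The Gram matrix of the $\sigma_{ab}$, $a\le b$, is invertible. So $T^{ab}$ is a rational function of $T^{1j},f_i,f_{1c},f_{cd}$ and the derivatives of $g$. The first equation then gives $f_{11}$ in the same terms. The second one gives $\partial_1T^{1l}$ in terms of these quantities and their derivatives along $x_2,\dots,x_n$.

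Now differentiate, and use induction on the number of factors $\partial_1$. Every derivative of $f$ at the origin of order $\le k$ is a rational function, with coefficients in $\cR_2$, of
\begin{itemize}
\item the derivatives of $f$ of order $\le k$ with at most one factor $\partial_1$, and
\item the derivatives of the $T^{1j}$ of order $\le k-2$ with no factor $\partial_1$.
\end{itemize}
Hence $\cR_k$ has transcendence degree $O(k^{n-1})$ over $\cR_2$. But by \eqref{dim} this degree is at least a positive multiple of $k^n$ for large $k$.
\end{proof}

The other two lemmas concern second fundamental forms $\sigma:S^2\C^n\to\cN=\C^{q-n}$. Let $\Omega$ be a non-empty open set of non-zero complex covectors. We call $\sigma$ \emph{$\Omega$-good} if every $\xi\in\Omega$ is good and the scalar product is non-degenerate on $\sigma(S^2\ker\xi)$.

\begin{lem}\label{lines}
Let $\cW$ be a non-empty set of $\Omega$-good forms. Suppose that whenever $\sigma\in\cW$, $\xi\in\Omega$ and $\nu\in\Pi_\xi$, the form $\sigma_t=\sigma+t\nu\xi^2$ is in $\cW$ for small $t\in\C$. Then:
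\begin{enumerate}
\item no covector $\xi_0\ne0$ is bad for all members of $\cW$;
\item for some member of $\cW$, the set of bad covectors has codimension at least $2$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Suppose that $\xi_0$ is always bad. Choose $\sigma\in\cW$ for which $V=\sigma(S^2\ker\xi_0)$ has maximal dimension, and $0\neq T\in S^2\ker\xi_0$ with $\sigma(T)=0$. If $T(\xi,\xi)\neq0$ and $t\neq0$, then $\sigma_t(S^2\ker\xi_0)=V+\C\nu$. So $\Pi_\xi\subset V$ for these $\xi$, and by continuity for all $\xi\in\Omega$. Hence $\sigma_t(S^2\ker\xi_0)=V$ for small $t$. The same argument then applies to $\sigma_t$, and gives $\Pi_\eta(\sigma_t)\subset V$ for all $\eta\in\Omega$.

Fix $\eta\in\Omega$ and $\nu'\in\Pi_\eta(\sigma)$ with $\nu'\cdot\nu'\ne0$. For $\xi$ near $\eta$, choose $\nu\in\Pi_\xi$ with $\nu\cdot\nu'\ne0$. Extend $\nu'$ to a smooth curve $\nu'_t\in\Pi_\eta(\sigma_t)\subset V$. Its velocity $\mu\in V$ at $t=0$ satisfies $\sigma\cdot\mu=-(\nu\cdot\nu')\xi^2$ on $\ker\eta$. As $\xi$ varies, these squares span all quadratic forms on $\ker\eta$. So the map $\mu\mapsto(\sigma\cdot\mu)|_{\ker\eta}$ is already surjective on $V$, and its kernel $\Pi_\eta$ lies in $V$. Thus $V=\cN$, which is absurd since $\dim V<s-n<q-n$.

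2. Let $G_\sigma$ be the greatest common divisor of the minors $\Delta$, and choose $\sigma\in\cW$ such that $\deg G_\sigma$ is minimal. Consider a line $\sigma_t$ with $\nu\ne0$. For $\eta$ near $\xi$ we have $\nu\notin\sigma(S^2\ker\eta)$, so $\eta$ is good for $\sigma_t$ for \emph{all} $t\in\C$. Let $G(t,\eta)$ be the greatest common divisor of the minors of $\sigma_t$, as polynomials in $(t,\eta)$. For $\eta$ near $\xi$, the polynomial $G(\cdot,\eta)$ has no zeros. Therefore $G$ does not depend on $t$.

Now $G$ divides $G_\sigma$, and $G=G_{\sigma_t}$ for all but finitely many $t$. By minimality, $G_{\sigma_t}=G_\sigma$ for small $t$, up to constant factors. So the members of $\cW$ with this same divisor form a set that satisfies our hypothesis. By part 1, $G_\sigma$ has no zero other than the origin, and hence it is constant.
\end{proof}

\begin{lem}\label{span}
If $\sigma$ is $\Omega$-good and its bad covectors form a set of codimension at least $2$, then the plane waves with $\xi\in\Omega$ span $\fg_j$, for each $j\ge2$.
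\end{lem}
\begin{proof}
Let $\varphi\mapsto\ell(\partial)\cdot\varphi$ be a functional that kills these waves, where $\ell(\xi)$ is an $\cN$-valued homogeneous polynomial of degree $j$. Then the system $T\xi=0$, $\sigma(T)=\ell(\xi)$ is solvable for $\xi\in\Omega$, and therefore for all good $\xi$. Its unique solution $T(\xi)$ is holomorphic and homogeneous. It extends across the bad set, so it is a polynomial. If $\sigma\cdot\varphi=\partial^{\rm s}\alpha$, then $\ell(\partial)\cdot\varphi=T^{il}(\partial)\partial_i\alpha_l=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
The height of $\cJ\cap\cR_k$ is non-decreasing in $k$. If the proposition fails, it is equal to a constant $c$ for large $k$. A prime of height $c$ containing $\cJ\cap\cR_{k+1}$ is then generated by its intersection with $\cR_k$. There are finitely many such primes for each $k$. So there is a prime $\fp\supset\cJ$ of $\cR$ such that, for large $k$, the ideal $\fp_k=\fp\cap\cR_k$ generates $\fp$ and is minimal over $\cJ\cap\cR_k$.

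By minimality, for each $\psi\in\fp$ there is $u\notin\fp$ with $u\psi\in\sqrt\cJ$. Since $D(u\psi)\equiv uD\psi$ modulo $\psi$, Lemma \ref{cross} gives
\begin{equation}\label{char}
\Delta(D\psi)\in\fp\qquad\text{for all $\psi\in\fp$ and all minors }\Delta.
\end{equation}
Next, a skew-symmetric matrix $A$ defines a derivation $X_A$ of $\cR$ by $f\mapsto Af$. It commutes with the $D_i$, and $X_AL=-L\circ A$. So it preserves $\cJ$. If $(u\psi)^m\in\cJ$, then applying $X_A^m$ shows that $X_A\psi\in\fp$. Thus $X_A$ preserves $\fp$.

Let $\Omega$ be a small complex neighbourhood of a real good covector of $z$. Then all complex jets near $z$ are $\Omega$-good, and for some minor, $\Delta(\xi)$ is a unit of $\cR_2$ for all $\xi\in\Omega$. Take $\xi\in\Omega$, and let $\nu$ be the orthogonal projection of a constant vector onto $\Pi_\xi$. For $j\ge2$, let $X_j$ be the derivation of $\cR_j$ that sends $\partial^\beta f$ to $\xi^\beta\nu$ for $|\beta|=j$, and kills the functions of the $(j-1)$-jet. It is well defined because plane waves lie in $\fg_j$.

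We claim that $X_j$ preserves $\fp_j$. This is clear for large $j$, and we descend from $j+1$ to $j$. For $\psi\in\fp_j$ we have $X_{j+1}D\psi=(X_j\psi)\,\xi$. If $\Delta$ has degree $m$, then \eqref{char} and the inductive hypothesis give
$$m!\,(X_j\psi)^m\Delta(\xi)=X_{j+1}^m\Delta(D\psi)\in\fp .$$
So $X_j\psi\in\fp$, as claimed.

Let $W$ be a small irreducible representative of the zero set of $\fp_2$. The integral curves of $X_2$ are the lines $\sigma+t\nu\xi^2$, and $W$ is invariant under them. So Lemma \ref{lines} applies to the fibres of $W$ over $1$-jets. By its second part and Lemma \ref{span}, for each $j$ the fields $X_j$ span $\fg_j$ at the generic point of $W$. Hence $\fp_j$ is preserved by all derivations along $\fg_j$.

For $j\ge3$ this says that $\fp_j$ is generated by $\fp_{j-1}$. For $j=2$, together with the rotations and Lemma \ref{janet}, it says that $W$ is the preimage of an analytic subset $W_0$ of the complexification of $M$. If $W_0$ were a proper subset, some $\psi(x)\in\fp$ would have a non-zero differential $\xi_0$ at a point of $W_0$. By \eqref{char}, $\xi_0$ would be bad for all jets of $W$ over that point, against the first part of Lemma \ref{lines}. Therefore $\fp=0$, and this contradicts Lemma \ref{nonzero}.
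\end{proof}

We now make this result global. Let $\rho=\rho(k)$ be the dimension of the fibres of $\Gamma_k\to M$.

\begin{cor}\label{global}
Let $f:M\to\R^q$ be a smooth admissible isometric immersion. For all large $k$ there are finitely many functions $\psi_l$ and linear differential operators $P_l$, whose coefficients are real analytic functions on a neighbourhood of $j^kf(M)$ in $J^k$, with these properties.
\begin{enumerate}
\item The zero set $Z$ of $\Psi=\sum\psi_l^2$ in $\Gamma_k$ has dimension less than $\rho$.
\item $L_FP_l(F)=\psi_l(F)\,\Id+Q_l(F)$, where the coefficients of $Q_l(F)$ are bounded by $C|j^{k+1}E(F)|$ at all real or complex $(k+2)$-jets close to $j^{k+2}f(M)$.
\end{enumerate}
\end{cor}
\begin{proof}
Take adjoints with respect to $g$. The equation $P^*L^*=\psi\,\Id$ is linear and algebraic in $\psi$ and the coefficients of $P^*$. So its solutions with $P^*$ of order at most $m$ form a coherent analytic sheaf on $\Gamma_k$, for $k\ge m+2$. The common zero set of the corresponding functions $\psi$ can only decrease when $m$ and $k$ grow. By Proposition \ref{height} and compactness, for large $m$ and $k$ it has codimension greater than $n$ near $j^kf(M)$.

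Coherent sheaves on real analytic manifolds are generated by their global sections \cite{Car2,Gra}. We choose finitely many sections $(\psi_l,P_l^*)$ that generate ours near $j^kf(M)$, and increase $k$ so that the coefficients of the $P_l$ are functions on $\Gamma_k$. This gives 1. Then we extend the coefficients by a fibre-preserving analytic retraction onto $\Gamma_k$. The coefficients of $Q_l$ vanish on $\Gamma_{k+1}$, so 2 follows from the first part of Lemma \ref{janet}.
\end{proof}

\section{Construction of approximate immersions}

We fix $f,k,Z,\Psi$ as in Corollary \ref{global}, and put $\kappa=k+3$. The aim of this section is the following result. Its essential point is that $a$ does not depend on $N$.

\begin{teo}\label{almost}
There is $a>0$ with the following property. For every $N$ and all small $\ep>0$ there is a smooth map $F_\ep:M\to\R^q$ such that, for all $m\ge0$,
$$\|F_\ep-f\|_{C^m}\le C\ep^{\kappa-m},\qquad\|E(F_\ep)\|_{C^m}\le C\ep^{N-m},\qquad\Psi(F_\ep)\ge\ep^a\ \text{ on }M.$$
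The constant $C$ depends on $m$ and $N$, but not on $\ep$.
\end{teo}

We begin with the phases of the waves. At any point of $M$, the metric is a combination with positive coefficients of $s$ squares of covectors that form a basis of $S^2T^*M$. We may take these covectors good, since good covectors are dense. We extend them as differentials of local functions and use a partition of unity by squares. This gives finitely many smooth functions $\theta_1,\dots,\theta_J$ on small open sets $U_j$ with $d\theta_j$ non-zero and good, functions $\chi_j\in C^\infty_c(U_j)$, and fibrewise linear forms $\ell_j$, such that
$$g=\sum\chi_j^2\,d\theta_j^2,\qquad h=\sum\chi_j^2\,\ell_j(h)\,d\theta_j^2\quad\text{for all symmetric }h.$$

For $\lambda\in\Z^J$, let $C_\lambda$ be the intersection of the supports of the $\chi_j$ with $\lambda_j\ne0$, and let $C_0=M$. For a given $N$, the construction below involves a finite set of $\lambda$'s, which depends only on $N$ and $J$. We replace $\theta_j$ by $\Lambda^j\theta_j$ and $\chi_j$ by $\Lambda^{-j}\chi_j$, with $\Lambda$ large. Then, for each $\lambda\ne0$ in that set, the covector $\omega_\lambda=\sum\lambda_jd\theta_j$ is non-zero and good on $C_\lambda$, because its last non-zero term dominates the others.

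We shall compute with real finite sums
$$u=\sum_{b,\lambda}\ep^b\,u_{b,\lambda}(x)\,e^{i\lambda\cdot\theta/\ep},$$
where the $u_{b,\lambda}$ are smooth, independent of $\ep$, and supported in $C_\lambda$. These sums are closed under products and derivatives. The part with $\lambda=0$ is the \emph{mean} $\langle u\rangle$. We write $u=O(\ep^b)$ if only powers $\geq b$ occur; in that case $du=O(\ep^{b-1})$ and $\|u\|_{C^m}\le C\ep^{b-m}$. For symmetric tensors we set
$$\cE_b=\{h:\ h=O(\ep^b),\ \langle h\rangle=O(\ep^{b+\kappa-2})\}.$$

Choose unit fields $\nu_j\in\Pi_{d\theta_j}$ on $U_j$, and write $\sigma\cdot\nu_j=d\theta_j\,\alpha_j$. For a function $u=\langle u\rangle=O(\ep^b)$ supported in the support of $\chi_j$, let
$$w_j(u)=\sqrt2\,u\,\big(\nu_j\cos(\theta_j/\ep)+\ep\,df(\alpha_j^\sharp)\sin(\theta_j/\ep)\big).$$
By \eqref{lin}, $L_fw_j(u)$ is $O(\ep^{b+1})$ and has mean zero. Our first approximation is
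$$F^0=(1-\tfrac12\ep^{2\kappa-2})f+W,\qquad W=\ep^\kappa\sum w_j(\chi_j).$$
We have
\begin{equation}\label{dW}
dW=-\sqrt2\,\ep^{\kappa-1}\sum\chi_j\nu_j\sin(\theta_j/\ep)\,d\theta_j+O(\ep^\kappa).
\end{equation}
So $\langle dW\cdot dW\rangle=\ep^{2\kappa-2}g+O(\ep^{2\kappa-1})$. This compensates the shrinking, and $E(F^0)\in\cE_{\kappa+1}$. We write $L^0=L_{F^0}$.

\begin{lem}\label{inv}
There is a linear operator $S$, acting on the coefficients of our sums by differential operators, such that for all $b$ and all $h\in\cE_b$,
$$Sh=O(\ep^b),\qquad\langle Sh\rangle=0,\qquad h-L^0Sh\in\cE_{b+N}.$$
\end{lem}
\begin{proof}
If $w=O(\ep^b)$, then $L^0w-L_fw=2\,d(F^0-f)\cdot dw=O(\ep^{b+\kappa-2})$.

For a term $h_\lambda e^{i\lambda\cdot\theta/\ep}$ with $\lambda\ne0$, let $(\alpha,\nu)$ be the solution of least norm of $2\omega_\lambda\alpha-2\sigma\cdot\nu=h_\lambda$. It exists by \eqref{symb}. Define $S_1h$ as the sum of the terms $(\nu-i\ep\,df(\alpha^\sharp))e^{i\lambda\cdot\theta/\ep}$. By \eqref{lin}, $L_fS_1h=h-\langle h\rangle+O(\ep^{b+1})$, and this has mean zero. So the residual $h-L^0S_1h$ has a mean $h'=O(\ep^{b+\kappa-2})$, and the rest of it is $O(\ep^{b+1})$.

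Next let $w=\frac12\ep^{2-\kappa}\sum w_j(\chi_j\ell_j(h'))$, which is $O(\ep^b)$. By \eqref{dW},
$$\langle L^0w\rangle=\sum\chi_j^2\ell_j(h')\,d\theta_j^2+O(\ep^{b+\kappa-1})=h'+O(\ep^{b+\kappa-1}),$$
and the rest of $L^0w$ is $O(\ep^{b+1})$. So, with $S_0h=S_1h+w$, the operator $\Id-L^0S_0$ maps $\cE_b$ into $\cE_{b+1}$. We take $S=S_0\sum_{i<N}(\Id-L^0S_0)^i$.
\end{proof}

Now we insert the parameters. Put $p=4\kappa$. Let $\zeta_1,\dots,\zeta_A:M\to\R^q$ be smooth maps independent of $\ep$, to be chosen later, and let $\zeta=\zeta_c=\sum c_i\zeta_i$, with $c$ in the unit ball of $\R^A$. Write $|du|^2=du\cdot du$ and
$$\Xi_c(v)=E(F^0)+\ep^pL^0\zeta+|d(\ep^p\zeta+v)|^2 .$$
Then $E(F^0+\ep^p\zeta+v)=\Xi_c(v)+L^0v$. Define
$$v_0=0,\qquad v_{i+1}=-S\,\Xi_c(v_i),\qquad F_c=F^0+\ep^p\zeta_c+v_N.$$

\begin{lem}\label{family}
We have $F_c-f=O(\ep^\kappa)$ and $E(F_c)=O(\ep^N)$. There is a linear differential operator $R$, whose order depends neither on $\ep$ nor on the $\zeta_i$, such that
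\begin{equation}\label{dep}
F_c=F_0+\ep^p\zeta_c+R(L_f\zeta_c)+O(\ep^{p+\kappa-1}).
\end{equation}
All the coefficients of these sums are polynomials in $c$.
\end{lem}
\begin{proof}
If $v=O(\ep^{\kappa+1})$, then $\Xi_c(v)\in\cE_{\kappa+1}$. If $v'$ is another such sum and $v-v'=O(\ep^b)$, then $\Xi_c(v)-\Xi_c(v')=O(\ep^{b+\kappa-1})$, which lies in $\cE_{b+1}$. Hence $v_{i+1}-v_i=O(\ep^{\kappa+1+i})$, and
$$E(F_c)=(\Id-L^0S)\Xi_c(v_N)+L^0(v_N-v_{N+1})=O(\ep^N).$$

Let $v_i^0$ be the value of $v_i$ for $c=0$, and let $y_i=v_i-v_i^0$. Then
$$y_{i+1}=-S\Big(\ep^pL_f\zeta+2\,dv_i^0\cdot dy_i+\big[\,2\ep^pd(F^0-f+v_i^0)\cdot d\zeta+|d(\ep^p\zeta+y_i)|^2\,\big]\Big).$$
Since $\ep^pL_f\zeta\in\cE_{p-\kappa+2}$, induction gives $y_i=O(\ep^{p-\kappa+2})$. The first term in the square bracket is $O(\ep^{p+\kappa-1})$. Its mean is $O(\ep^{p+2\kappa-2})$, because $W$ and $v_i^0$ have mean zero. The second term is $O(\ep^{2p-2\kappa+2})$. As $p=4\kappa$, the whole bracket lies in $\cE_{p+\kappa-1}$.

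Define $R_0=0$ and $R_{i+1}h=-S(\ep^ph+2\,dv_i^0\cdot dR_ih)$. By induction, $y_i=R_i(L_f\zeta)+O(\ep^{p+\kappa-1})$. We take $R=R_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
We may assume that $N\ge k+p\rho+2$. By Lemma \ref{family}, every $F_c$ satisfies the first two estimates, uniformly in $c$. It remains to choose $c$.

Let $k'$ be $k$ plus the order of $R$. Choose the $\zeta_i$ so that their $(k'+1)$-jets span the fibre of $J^{k'+1}$ over each point of $M$. By Lemma \ref{janet}, each vector tangent to the fibre of $\Gamma_k$ at $j_x^kf$ lifts to a vector tangent to the fibre of $\Gamma_{k'+1}$. So for each $x$ there is a $\rho$-dimensional subspace $V_x\subset\R^A$ on which
$$j_x^{k'}(L_f\zeta_c)=0,\qquad|j^k_x\zeta_c|\ge C^{-1}|c|.$$
By compactness, $C$ can be taken independent of $x$. If $c-c'\in V_x$, the term with $R$ in \eqref{dep} does not contribute to $j^k_x(F_c-F_{c'})$, and the last term contributes at most $C\ep^{p+2}|c-c'|$. So for small $\ep$,
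$$|j_x^k(F_c-F_{c'})|\ge C^{-1}\ep^p|c-c'|\qquad\text{whenever }c-c'\in V_x.$$
By Fubini's theorem, for any jet $z$ over $x$ and any $\eta>0$,
\begin{equation}\label{meas}
{\rm vol}\,\{c:\ |j^k_xF_c-z|\le\eta\}\le C(\eta\,\ep^{-p})^\rho .
\end{equation}

The analytic set $Z$ is the image of a manifold of dimension at most $\rho-1$ under a proper analytic map \cite[Theorem 0.1]{BiMi}. So its part in a fixed compact neighbourhood of $j^kf(M)$ is covered by $C\eta^{1-\rho}$ balls of radius $\eta$. The maps $x\mapsto j^k_xF_c$ are uniformly Lipschitz, and they tend to $j^kf$ as $\ep\to0$. If $j^kF_c(M)$ comes within distance $\eta$ of $Z$, then $|j^k_xF_c-z|\le C\eta$ for the centre $z$ of one of the balls, where $x$ is the base point of $z$. By \eqref{meas}, the set of such $c$ has volume at most $C\eta\,\ep^{-p\rho}$.

Take $\eta=\ep^{p\rho+1}$. For small $\ep$ there is then some $c$ for which $j^kF_c(M)$ stays at distance at least $\eta$ from $Z$. We let $F_\ep=F_c$. By Lemma \ref{janet}, the jets of $F_\ep$ are within $C\ep^{N-k}\le\eta/2$ of their retractions to $\Gamma_k$. The \L ojasiewicz inequality \cite[\S 6]{BiMi} gives $\Psi\ge C^{-1}{\rm dist}(\cdot,Z)^B$ on a compact neighbourhood of $j^kf(M)$ in $\Gamma_k$, with $B$ depending only on $\Psi$ and that neighbourhood. So we can take $a=B(p\rho+1)+1$. (If $Z$ does not meet $j^kf(M)$, any $c$ and any $a>0$ will do.)
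\end{proof}

\section{Analytic isometric immersions}

We are now ready for the four-dimensional problem.

\begin{teo}\label{surf}
Every closed real analytic Riemannian surface, orientable or not, has a real analytic isometric immersion into $\R^4$. So does the hyperbolic plane.
\end{teo}

It is a consequence of the following approximation theorem.

\begin{teo}\label{approx}
Let $(M,g)$ be a closed real analytic Riemannian manifold of dimension $n\ge2$, and let $q>n(n+1)/2$. Every smooth admissible isometric immersion $f:M\to\R^q$ is the limit in the $C^\infty$ topology of a sequence of real analytic isometric immersions. If $f$ is an embedding, these may be taken to be embeddings.
\end{teo}

\begin{proof}[Proof of Theorem \ref{surf}]
We use the following result of \cite{OAI}: \emph{every closed smooth Riemannian surface has a smooth isometric immersion into $\R^4$ whose second fundamental form is non-zero at every point}. Existence is the main theorem of that paper. The immersion is produced there by finitely many applications of the primitive addition proposition in its Section 3, and the non-vanishing of the second fundamental form is one of the conclusions of that proposition.

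A non-zero $\sigma$ on a plane has $\sigma(v,v)\ne0$ for some $v$. So this immersion is admissible, and Theorem \ref{approx} applies with $q=4>3$. For the hyperbolic plane, compose the covering map onto a closed hyperbolic surface with an analytic isometric immersion of that surface.
\end{proof}

\begin{remark}
By the Gauss equation, both the curvature $K$ and its differential vanish at the zeros of $\sigma$. So if $K$ and $dK$ have no common zero, every smooth isometric immersion is admissible, and only the bare existence statement of {\rm\cite{OAI}} is needed. This covers the hyperbolic plane and the round projective plane.
\end{remark}

\begin{proof}[Proof of Theorem \ref{approx}]
Take $k$ as in Corollary \ref{global}, as large as we wish, and $a$ as in Theorem \ref{almost}. We shall fix $N$ at the end. Put $F=F_\ep$, $b=a+3$ and $r=\ep^b$. Embed $M$ analytically in some $\R^d$ \cite{Gra}. Let $M_t$ be the $t$-neighbourhood of $M$ in its complexification, and let $\|\cdot\|_t$ be the supremum norm on $M_t$.

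First we replace $F$ by an analytic map. Extend $F$ to $\R^d$ by means of a fixed tubular neighbourhood and a fixed cut-off. The analytic smoothing lemma \cite[Lemma 3]{Sal} gives an entire map $G$, real on $\R^d$, such that for $|y|\le r$, all $m$ and $|\beta|\le m$,
$$\Big|\partial^\beta G(x+iy)-\sum_{|\gamma|\le m-|\beta|}\partial^{\beta+\gamma}F(x)\frac{(iy)^\gamma}{\gamma!}\Big|\le C_m\,r^{m-|\beta|}\|F\|_{C^m}.$$
The norm $\|F\|_{C^{k+3}}$ is bounded. So the $(k+2)$-jets of $G$ on $M_r$ are within $Cr$ of those of $F$ at the nearest points of $M$.

For general $m$ we have $\|F\|_{C^m}\le C\ep^{-m}$. The derivatives of $E(G)$ of order $j\le m-2$ are then bounded on $M$ by $C(\ep^{N-j}+r^{m-1-j}\ep^{-2m})$, and those of order $m-1$ are bounded on $M_r$ by $C\ep^{-2m}$. Since $r\le\ep^3$, Taylor's formula with $m=N+3$ gives
$$\|E(G)\|_r\le C(\ep^N+r^{m-1}\ep^{-2m})\le C\ep^N .$$

Now let $r_i=r(1+2^{-i})/2$ and $G_0=G$. Suppose that $G_i$ is holomorphic on $M_{r_i}$, real on $M$, and that $\|j^{k+2}(G_i-G)\|_{r_i}\le r$. For small $\ep$, Corollary \ref{global} applies to $G_i$, and $|\Psi(G_i)|\ge\ep^a/2$ on $M_{r_i}$. With $E_i=E(G_i)$, and all coefficients evaluated at $G_i$, define
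$$w_i=-\sum_lP_l\Big(\frac{\psi_l}{\Psi}E_i\Big),\qquad G_{i+1}=G_i+w_i .$$
Then
$$E_{i+1}=-\sum_lQ_l\Big(\frac{\psi_l}{\Psi}E_i\Big)+dw_i\cdot dw_i .$$
Put $e_i=\|E_i\|_{r_i}$. The bound on $Q_l$ and the Cauchy estimates give
$$\|j^{k+2}w_i\|_{r_{i+1}}\le A_ie_i,\qquad e_{i+1}\le A_i^2e_i^2,\qquad A_i=C\ep^{-a}(2^i/r)^\mu\geq1,$$
where $\mu$ depends only on $k$ and on the orders of the $P_l$.

The numbers $x_i=A_{i+1}^2e_i$ satisfy $x_{i+1}\le x_i^2$ and $x_0\le C\ep^{N-2a-2b\mu}$. Since $a$, $b$ and $\mu$ do not depend on $N$, we can fix $N>2a+2b\mu+b$. For small $\ep$ we then have $x_0\le r/2$, and hence $\sum A_ie_i\le2x_0\le r$. So the induction continues for all $i$.

The maps $G_i$ converge on $M_{r/2}$ to a holomorphic map $\hat F$, real on $M$, with $E(\hat F)=0$. Its distance to $f$ in $C^{k+2}$ tends to zero with $\ep$. As $k$ is arbitrarily large and embeddings of $M$ form a $C^1$-open set, the theorem follows.
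\end{proof}

The same iteration shows that these immersions are far from rigid.

\begin{cor}\label{bend}
Let $\hat F$ be one of the analytic immersions just constructed. The space of analytic maps $w$ with $L_{\hat F}w=0$ is infinite-dimensional. For each such $w$ there is a family $\hat F_t=\hat F+tw+O(t^2)$ of analytic isometric immersions that depends analytically on $t$.
\end{cor}
\begin{proof}
Since $E(\hat F)=0$ and $\Psi(\hat F)\ne0$, the operator $Ph=\sum P_l(\psi_lh/\Psi)$ is an exact right inverse of $L_{\hat F}$. By Lemma \ref{janet}, any vector tangent to the fibre of $\Gamma_j$ at $j^j_x\hat F$ is the $j$-jet of an analytic map $v$ such that $L_{\hat F}v$ vanishes at $x$ to any prescribed order. Then $v-PL_{\hat F}v$ lies in the kernel and has the same $j$-jet. The dimension of these fibres tends to infinity with $j$, and this proves the first assertion.

For the second one, start the iteration at $\hat F+tw$, with $\ep$ fixed and $r$ small and fixed. The initial error is $t^2\,dw\cdot dw$. So the iteration converges uniformly for small complex $t$, and the total correction is $O(t^2)$.
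\end{proof}

\begin{remark}
A flat torus in $\R^4$ with regular Gauss map has $\sigma\ne0$ everywhere. This includes the Hopf tori and the tori constructed in {\rm\cite{GaMi}}. Each of them is therefore a $C^\infty$ limit of analytic immersions of the same flat torus, all of them flexible in the sense of Corollary \ref{bend}.
\end{remark}

\begin{remark}
For $n\ge3$, Theorem \ref{approx} reduces the analytic problem in $\R^q$, $q>s$, to the construction of a smooth admissible isometric immersion; it does not construct one. We do not know whether admissibility can be dropped. We also make no claim about non-compact manifolds, other than the coverings of closed ones.
\end{remark}

\begin{thebibliography}{999999}

\bibitem[BCG]{BCG} R.L. Bryant, S.S. Chern, R.B. Gardner, H.L. Goldschmidt, P.A. Griffiths, {\it Exterior differential systems}. Springer, New York, 1991.

\bibitem[Bia]{Bia} L. Bianchi, Sulle superficie a curvatura nulla in geometria ellittica, {\it Ann. Mat. Pura Appl.}, {\bf 24} (1896), 93--129.

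\bibitem[BiMi]{BiMi} E. Bierstone, P.D. Milman, Semianalytic and subanalytic sets, {\it Publ. Math. IH\'ES}, {\bf 67} (1988), 5--42.

\bibitem[Car1]{Car1} \'E. Cartan, Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien, {\it Ann. Soc. Polon. Math.}, {\bf 6} (1927), 1--7.

\bibitem[Car2]{Car2} H. Cartan, Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes, {\it Bull. Soc. Math. France}, {\bf 85} (1957), 77--99.

\bibitem[DeL]{DeL} R. De Leo, Proof of a Gromov conjecture on the infinitesimal invertibility of the metric inducing operators, arXiv:1711.01709.

\bibitem[GaMi]{GaMi} J.A. G\'alvez, P. Mira, Isometric immersions of $\R^2$ into $\R^4$ and perturbation of Hopf tori, arXiv:math/0301075.

\bibitem[Gra]{Gra} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, {\it Ann. of Math.}, {\bf 68} (1958), 460--472.

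\bibitem[GrJa]{GrJa} R.E. Greene, H. Jacobowitz, Analytic isometric embeddings, {\it Ann. of Math.}, {\bf 93} (1971), 189--204.

\bibitem[Gro1]{Gro1} M. Gromov, {\it Partial differential relations}. Springer, Berlin, 1986.

\bibitem[Gro2]{Gro2} M. Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems, {\it Bull. Amer. Math. Soc.}, {\bf 54} (2017), 173--245.

\bibitem[Jan]{Jan} M. Janet, Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien, {\it Ann. Soc. Polon. Math.}, {\bf 5} (1926), 38--43.

\bibitem[Kal]{Kal} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, {\it Ark. Mat.}, {\bf 16} (1978), 29--50.

\bibitem[Kit]{Kit} Y. Kitagawa, Periodicity of the asymptotic curves on flat tori in $S^3$, {\it J. Math. Soc. Japan}, {\bf 40} (1988), 457--476.

\bibitem[Nas1]{Nas1} J. Nash, $C^1$ isometric imbeddings, {\it Ann. of Math.}, {\bf 60} (1954), 383--396.

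\bibitem[Nas2]{Nas2} J. Nash, Analyticity of the solutions of implicit function problems with analytic data, {\it Ann. of Math.}, {\bf 84} (1966), 345--355.

\bibitem[OAI]{OAI} OpenAI, Smooth isometric immersions of closed surfaces into Euclidean four-space, preprint, September 2026, github.com/openai/math (result 333).

\bibitem[Sal]{Sal} D.A. Salamon, The Kolmogorov--Arnold--Moser theorem, {\it Math. Phys. Electron. J.}, {\bf 10} (2004), Paper 3.

\bibitem[Zeh]{Zeh} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, {\it Comm. Pure Appl. Math.}, {\bf 28} (1975), 91--140.

\end{thebibliography}
\end{document}
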